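\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath}

\title{The Genus of Curves Near the Serre--Weil Bound\\
over Finite Fields of Non-Square Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\F{\mathbb{F}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cU{\mathcal{U}}
\def\eps{\varepsilon}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{exa}{Example}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
Let $q$ be an odd power of a prime. It is known that a curve over $\F_q$
which meets the Serre--Weil bound has genus at most about $q/2$. We show
that its genus is $O(\sqrt q\log q)$, and $O(\sqrt q)$ if $q$ is prime.
Beyond that range we lower the bound to $q+1+(2\sqrt q-2+\eps)g$.
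The proof applies the St\"ohr--Voloch method to Picard bundles.
\end{abstract}

\section{Introduction}

Let $N$ be the number of rational points on a curve of genus $g$ over
$\F_q$. Weil's inequality
\begin{center}
(W) \hspace{20pt} $N\le q+1+2g\sqrt q$
\end{center}
was sharpened by Serre \cite{Se} to
\begin{center}
(SW) \hspace{20pt} $N\le q+1+gm,\quad m=[2\sqrt q].$
\end{center}
When $q$ is a square, Ihara \cite{Ih} showed that equality forces
$g\le(q-\sqrt q)/2$, and the Hermitian curve reaches this genus.
Lauter \cite[Proposition 1]{La} extended the argument to every $q$:
equality in (SW) forces
\begin{equation}\label{ihara}
g\le\frac{q^2-q}{m^2+m-2q}=\Bigl(\frac12+o(1)\Bigr)q.
\end{equation}

For some non-square $q$ much more is true. By Galois descent, Lauter
\cite[Theorem 1]{La} excluded equality for
$q=2^3,2^5,2^{13},3^3,3^5,5^3,5^7$ from genus $3$, $4$ or $7$ onwards,
according to the field. That method needs the Frobenius eigenvalue to be a
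power in the ring which it generates. Howe and Lauter \cite{HL1,HL2} found
further obstructions for an isogeny class to contain a Jacobian, and
Zaytsev \cite{Za} treated cases of genus at most $10$ for six small values
of $m^2-4q$. Hallouin, Moustrou and Perret \cite{HMP} refined Ihara's bound
for $g\ge(q-\sqrt q)/2$. The methods of Stark \cite{St} and of St\"ohr and
Voloch \cite{SV} can improve (W) in smaller genus, for curves which carry
suitable linear series. For a general non-square $q$, however, we know of no
bound in the literature of smaller order than \eqref{ihara}.

In this paper we lower the exponent of $q$ in \eqref{ihara} from $1$ to
$1/2$ for all non-square $q$. We prove that (SW) cannot be met once
$g\ge c\sqrt q\log q$, where $c$ is an absolute constant, and that the
logarithm is unnecessary when $q$ is prime. Moreover, the bound is then
missed by an amount proportional to $g$.

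The sections follow the steps of the proof. Section \ref{defect} states the
result. Section \ref{orders} extends the basic inequalities of \cite{SV} to
vector bundles. Section \ref{gaps} shows that, on a curve close to (W), a
bundle of small slope has essentially no orders of size comparable to
$\sqrt q$. This is where we use that $q$ is not a square, and it replaces
the usual hypothesis that a linear series be classical. Section
\ref{picard} applies this to a Picard bundle and obtains many pencils of
degree $O(\sqrt q)$. Section \ref{pencils} multiplies these pencils to reach
a contradiction.

\section{Defect}\label{defect}

\noindent
NOTATION. Throughout, $q=p^e$ with $p$ prime and $e$ odd, and
$\kappa=\sqrt q$. Curves are smooth, projective and absolutely irreducible.
We write $N_q(g)$ for the largest value of $N$ in genus $g$. The
{\it defect} of a curve is $q+1+gm-N$.

\begin{thm}\label{main}
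For every $\eps>0$ there is a constant $c(\eps)$ such that, for all
non-square $q$ and all $g\ge c(\eps)\sqrt q\,\log(2q/p)$,
$$N_q(g)\le q+1+(2\sqrt q-2+\eps)g.$$
\end{thm}

Since $2\sqrt q<m+1$, we obtain:

\begin{cor}
In the range of Theorem \ref{main}, every curve has defect greater than
$(1-\eps)g$. In particular there is an absolute constant $c$ such that,
for non-square $q$, (SW) cannot be met when $g\ge c\sqrt q\,\log(2q/p)$.
\end{cor}

\begin{exa}
{\rm For $q=2^e$ with $e$ odd, the bound on the genus of a curve of
defect $0$ falls from about $2^{e-1}$ to $O(e2^{e/2})$. For $q=p$ it falls
from about $p/2$ to $O(\sqrt p)$.}
\end{exa}

\begin{rem}
{\rm The Hermitian curves show that the theorem is false for square $q$.
Our proof is by a limiting argument and gives no numerical value of
$c(\eps)$, so it does not replace the explicit results of \cite{La} for
individual fields. We do not know whether the logarithm can be removed for
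$e\ge3$, or whether curves of defect $0$ over non-square fields have
bounded genus.}
\end{rem}

The proof occupies the rest of the paper. Suppose that the theorem fails
for some $\eps\in(0,1)$. Then there is a sequence of curves $C/\F_q$, with
varying non-square $q$, such that
\begin{equation}\label{hyp}
N>q+1+(2\kappa-2+\eps)g,\qquad \frac{g}{\kappa\log(2q/p)}\to\infty .
\end{equation}
For a given $q$, the Drinfeld--Vl\u adu\c t theorem \cite{DV} says that
$\limsup_g N_q(g)/g\le\kappa-1$. So each $q$ occurs only finitely often.
Ihara's inequality \cite{Ih},
$$N-q-1\le\tfrac12\Bigl(\sqrt{(8q+1)g^2+4(q^2-q)g}-g\Bigr),$$
together with (W) and \eqref{hyp}, now gives
\begin{equation}\label{asym}
q\to\infty,\qquad \kappa=o(g),\qquad g\le(\tfrac12+o(1))q,\qquad
N\sim2g\kappa .
\end{equation}

We suppress the index of the sequence and choose a non-principal
ultrafilter on the set of indices. Limits and the symbols $o$, $O$, $\sim$
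refer to this ultrafilter, so every bounded sequence has a limit.
Assertions are meant to hold for a set of indices in the ultrafilter. A
{\it fixed} number is one independent of the index, and implied constants
may depend on fixed numbers.

From now on we work over $\overline{\F}_q$. Let $K$ be the function field
of $C$, $\omega$ its canonical bundle, and $F:C\to C$ the Frobenius
endomorphism of degree $q$. On $C\times C$ we use coordinates $(x,y)$ and
projections $p_1,p_2$. The diagonal $\Delta$ and the graph
$\Gamma=\{y=F(x)\}$ satisfy
$$\Delta^2=2-2g,\qquad \Gamma^2=q(2-2g),\qquad \Delta\cdot\Gamma=N.$$

\section{Orders}\label{orders}

\noindent
{\bf Definition } A {\it system} of rank $\rho\ge1$ and degree $d$ is a
surjection $V\otimes\cO_C\to\cG$, where $V$ is a finite-dimensional vector
space and $\cG$ is a vector bundle of rank $\rho$ and degree $d$. The map
$V\to H^0(\cG)$ need not be injective.

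\vspace{10pt}
Every subsheaf of $\cG$ has degree at most $d$, because the quotient is
globally generated. Every invertible subsheaf of $\bigwedge^s\cG$ also has
degree at most $d$, because
$\bigwedge^s\cG\cong\det\cG\otimes(\bigwedge^{\rho-s}\cG)^*$ embeds in a
direct sum of copies of $\det\cG$. The same holds for $F^*\cG$ with $qd$ in
place of $d$.

A local section $v$ of $V\otimes\cO_C$ defines a local section
$(x,y)\mapsto v(x)(y)$ of $p_2^*\cG$. Let $V_n\subset V\otimes\cO_C$ be the
subbundle of those $v$ which vanish to order at least $n$ along $\Delta$.
Taking leading terms gives an injection
\begin{equation}\label{gr}
V_n/V_{n+1}\hookrightarrow\cG\otimes\omega^n .
\end{equation}
We call $r_n=\rk(V_n/V_{n+1})$ the multiplicity of the {\it order} $n$, and
for real $t>0$ we put
$$R(t)=\sum_{n<t}r_n .$$
For an integer $n$, the map $V\to\cG/\cG(-nP)$ has rank at most $R(n)$ at
every point $P$, with equality at all but finitely many. Specializing the
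divisor $nP+nP'$ to $2nP$ shows that $R(2n)\le2R(n)$.

Choose a separating element $u\in K$, with Hasse derivatives
$\partial^{(i)}$, and put $z=u(x)-u(y)$. The completed local ring of
$C\times C$ at the generic point of $\Delta$ is $K[[z]]$, where $K$ is
embedded through $y$. An element $v\in V\otimes K$ expands as
$\sum_jc_j(v)z^j$, where $c_j(v)$ is the image of $\partial^{(j)}v$ in the
generic fibre $\cG_K$. Hence
\begin{equation}\label{hasse}
c_j(\partial^{(i)}v)=\binom{i+j}{i}c_{i+j}(v).
\end{equation}

The next two lemmas are versions in higher rank of the $p$-adic criterion
and of the main inequality of \cite{SV}.

\begin{lem}\label{padic}
If $p\nmid\binom ni$, then $r_n\le r_{n-i}$.
\end{lem}
Proof: We have $r_n=\dim_Kc_n(V_{n,K})$. By \eqref{hasse},
$\partial^{(i)}$ maps $V_{n,K}$ into $V_{n-i,K}$, and
$c_n(V_{n,K})\subset c_{n-i}(V_{n-i,K})$. $\square$

\begin{lem}\label{sv}
If $n$ is a positive integer with $2gn<N$, then
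$$R(n)\le\rho+\frac{(q+n)d}{N-2gn}.$$
\end{lem}
Proof: Let $W$ be the kernel of $V\otimes\cO_C\to F^*\cG$. It has corank
$\rho$ and degree $-qd$, and consists of the sections which vanish on
$\Gamma$. Put $W_i=W\cap V_i$ and $w_i=\rk(W_i/W_{i+1})$. Then
$W_i/W_{i+1}$ embeds in $\cG\otimes\omega^i(-\Gamma|_\Delta)$. Also
$\deg W_n\le0$, since $W_n$ lies in a trivial bundle. Adding degrees gives
\begin{equation}\label{svsum}
\sum_{i<n}w_i\bigl(N-(2g-2)i\bigr)\le(q+n)d.
\end{equation}
The lemma follows because $R(n)\le\rho+\sum_{i<n}w_i$. $\square$

\vspace{10pt}
We also need to compare vanishing along $\Delta$ with vanishing along
$\Gamma$.

\begin{lem}\label{det}
Let $A$ be a line bundle on $C$, and let
$\cH\subset p_1^*A\otimes p_2^*\cG$ be a subsheaf of rank $h$ generated by
global sections. Let $\lambda_1\le\dots\le\lambda_h$ and
$\mu_1\le\dots\le\mu_h$ be the exponents of the elementary divisors of this
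inclusion at the generic points of $\Delta$ and $\Gamma$. For $1\le s\le h$,
\begin{align}
N\sum_{j\le s}\mu_j&\le s\deg A+d+2g\sum_{j\le s}\lambda_j,\label{onD}\\
N\sum_{j\le s}\lambda_j&\le s\deg A+qd+2gq\sum_{j\le s}\mu_j.\label{onG}
\end{align}
\end{lem}
Proof: Among the exterior products of $s$ generating sections, the least
order of vanishing along $\Delta$ is $\lambda=\sum_{j\le s}\lambda_j$, and
the least along $\Gamma$ is $\mu=\sum_{j\le s}\mu_j$. A general linear
combination of these products attains both. It gives a section of
$p_1^*A^s(-\lambda\Delta-\mu\Gamma)\otimes p_2^*\bigwedge^s\cG$ whose
restrictions to $\Delta$ and to $\Gamma$ are non-zero. The bounds on
invertible subsheaves of $\bigwedge^s\cG$ and $\bigwedge^sF^*\cG$ yield
$$s\deg A+(2g-2)\lambda-N\mu\ge-d,\qquad
s\deg A-N\lambda+q(2g-2)\mu\ge-qd.\quad\square$$

\section{Gaps}\label{gaps}

In this section a system is given on each curve of the sequence. For a
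subbundle $\cU\subset\cG$, we write $R_\cU$ for the counting function of
the quotient system $V\otimes\cO_C\to\cG/\cU$. It can only decrease when
$\cU$ is enlarged.

\begin{prop}\label{gap}
Suppose that $d=o(\rho g)$, and fix $\eta,T>0$. Then there is a subbundle
$\cU\subset\cG$ of rank $o(\rho)$ such that
$$R_\cU(T\kappa)\le R(\eta\kappa)+\eta R(T\kappa).$$
In particular, if $\rho=1$, then $R(\eta\kappa)\ge(1-\eta)R(T\kappa)$.
\end{prop}

Call a sequence of subbundles $\cU$ {\it negligible} if $\rk\cU=o(\rho)$
and $\deg(\cG/\cU)=o(\rho g\kappa)$. The zero subbundle is negligible. For
$t>0$ put
$$\phi_\cU(t)=\lim\frac{R_\cU(t\kappa)}{R(T\kappa)},\qquad
\phi(t)=\inf_{\cU\ {\rm negligible}}\phi_\cU(t),\qquad
\psi(t)=\phi(t)-\phi(0^+).$$
These functions are non-negative and non-decreasing, and they are finite
because $R(2n)\le2R(n)$. We shall prove that $\psi=0$. The following lemma
deals with values of $t$ which are not integers.

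\begin{lem}\label{push}
Fix $t,\tau,a>0$ and an integer $\mu$ with $\mu-1<t-\tau$ and
$t+2\tau+a<\mu$. Then $\psi(t+\tau)\le(1+t/a)\psi(t)$.
\end{lem}
Proof: Fix $\delta\in(0,t)$ and choose a negligible $\cU$ with
$\phi_\cU(t)\le\phi(t)+\delta$. The part of the Harder--Narasimhan
filtration of $\cG/\cU$ with slopes greater than $2\delta g\kappa$ has
degree at most $\deg(\cG/\cU)$, and therefore has rank $o(\rho)$. Replacing
$\cU$ by the inverse image of this part, we may assume that all subsheaves
of $\overline\cG=\cG/\cU$ have slope at most $2\delta g\kappa$. In this
proof $V_j$, $r_j$ and $c_j$ refer to $\overline\cG$. Put
$n=\lceil t\kappa\rceil$ and $i=\lceil\tau\kappa\rceil$. Since $t>\tau$,
we have $n>i$.

\vspace{6pt}\noindent
{\it Step 1: most of $V_n$ is spanned by sections of small degree.}
By \eqref{gr},
$$-\deg V_n\le\sum_{j<n}r_j(2\delta g\kappa+2gj)
\le2g\kappa\Bigl(2\delta R_\cU(t\kappa)
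+t\bigl(R_\cU(t\kappa)-R_\cU(\delta\kappa)\bigr)\Bigr).$$
Let $A$ be a line bundle of degree $\lceil2ag\kappa\rceil$, so that
$h^0(A)=\chi(A)\sim2ag\kappa$. Put $H=H^0(V_n\otimes A)$, and let
$S\subset V_n$ be the subbundle generically spanned by $H$. As $S$ embeds
in a trivial bundle of the same rank, Riemann--Roch gives
$$h^0(A)\rk S\ge\dim H\ge h^0(A)\rk V_n+\deg V_n .$$
Using $\phi_\cU(\delta)\ge\phi(0^+)$, we deduce that
\begin{equation}\label{loss}
\lim\frac{\rk V_n-\rk S}{R(T\kappa)}\le
\frac{2\delta(\phi(t)+\delta)+t(\psi(t)+\delta)}{a}.
\end{equation}

\vspace{6pt}\noindent
{\it Step 2: the derivatives of these sections have few small elementary
divisors.}
For $j\ge0$ let $A_j$ be a line bundle of degree $\deg A+2g(j+1)$. The
sheaf of differential operators $A\to A_j$ of order at most $j$ is an
iterated extension of the line bundles $A_j\otimes A^{-1}\otimes\omega^{-k}$,
$0\le k\le j$. These have degree at least $2g$, so the sheaf is globally
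generated. Let $H_j\subset V\otimes H^0(A_j)$ be the span of the images of
$H$ under the global operators. After trivializing $A$ and $A_j$ at the
generic point, $H_j$ has the same $K$-span as the elements
$\partial^{(k)}v$ with $v\in H$ and $k\le j$.

Apply Lemma \ref{det} to the subsheaf $\cH\subset p_1^*A_i\otimes p_2^*\cG$
generated by $H_i$. Here we use $\cG$ itself, and
$\deg A_i\sim2(a+\tau)g\kappa$. Let $s$ be the number of $j$ with
$\lambda_j\le n+i$. We claim that $s=o(\rho)$.

Suppose not, so that $\rho=O(s)$. Fix $\beta\in(0,1)$ and put
$s'=\lceil\beta s\rceil$. Modulo $\cU$, the sheaf $\cH$ vanishes to order
at least $n-i$ along $\Delta$. Hence at most $\rk\cU=o(s')$ of the
$\lambda_j$ are less than $n-i$. Apply \eqref{onG} to $s'$ and divide by
$2gqs'$. Since $N\sim2g\kappa$ and $d=o(s'g)$, we get
$$\mu_{s'}\ge t-\tau-o(1)>\mu-1 .$$
As $\mu_{s'}$ is an integer, $\mu_j\ge\mu$ for all $j\ge s'$. Now apply
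\eqref{onD} to $s$ and divide by $2g\kappa s$. In the limit this gives
$$(1-\beta)\mu\le(a+\tau)+(t+\tau),$$
which is false for small $\beta$. This proves the claim.

\vspace{6pt}\noindent
{\it Step 3: their Taylor coefficients span a negligible subbundle.}
The image $I$ of $\cH$ in $\overline\cG_K[[z]]/(z^{n+i+1})$ is a
$K[[z]]$-module generated by $s$ elements. Thus the subspace of $I$ killed
by $z$ has dimension at most $s$. For $v\in H$ and $0\le k\le i$, the
module $I$ contains
$$z^k\partial^{(k)}v=\sum_{j=n}^{n+i}\binom jk c_j(v)z^j .$$
The integer matrix with entries $\binom jk$, where $n\le j\le n+i$ and
$0\le k\le i$, has determinant $1$. So $I$ contains each $c_j(v)z^j$, and
therefore each $c_j(v)z^{n+i}$. It follows that the $c_j(v)$, for $v\in H$
and $j\le n+i$, span a subspace of $\overline\cG_K$ of dimension at most
$s$.

Let $\cU'/\cU\subset\overline\cG$ be the subbundle with this generic fibre.
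It is generically spanned by the restrictions to $\Delta$ of the elements
of $H_{n+i}$, which are sections of $A_{n+i}\otimes\overline\cG$. Hence
$\deg(\cU'/\cU)\ge-s\deg A_{n+i}$. Since $s=o(\rho)$ and
$\deg A_{n+i}=O(g\kappa)$, the subbundle $\cU'$ is negligible. Modulo
$\cU'$, the sections of $S$ vanish to order greater than $n+i$ along
$\Delta$. Therefore
$$R_{\cU'}\bigl((t+\tau)\kappa\bigr)\le\dim V-\rk S
=R_\cU(t\kappa)+\rk V_n-\rk S .$$
Divide by $R(T\kappa)$, take limits using \eqref{loss}, and let
$\delta\to0$. $\square$

\vspace{10pt}\noindent
Proof of Proposition \ref{gap}: With $\mu=1$, $a=1/2$ and $\tau=t/2$,
Lemma \ref{push} gives $\psi(3t/2)\le(1+2t)\psi(t)$ for $t<1/4$. Iterate
this along $t_j=\frac14(\frac23)^j$, $j\ge1$. The product $\prod(1+2t_j)$
converges and $\psi(t_j)\to0$, so $\psi(1/4)=0$.

Suppose that $t_0=\sup\{t:\psi(t)=0\}$ is finite. If $t_0$ is not an
integer, Lemma \ref{push} with $a=\tau$ small and $t=t_0-\tau/2$ gives
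$\psi(t_0+\tau/2)=0$, a contradiction.

So $t_0$ is a positive integer. Because $e$ is odd, $(p^j/\kappa)^2$ is an
odd power of $p$ for every $j$, and it differs from $t_0^2$ by at least
$1/2$. We may therefore fix $\gamma\in(0,1/10)$ such that the interval
$[(t_0-2\gamma)\kappa,(t_0+2\gamma)\kappa]$ contains no power of $p$. Let
$Q$ be the largest power of $p$ below this interval, and let $i$ be the
largest multiple of $Q$ with $i\le(t_0-2\gamma)\kappa$. Then
$i\ge\frac12(t_0-2\gamma)\kappa\ge2\gamma\kappa$.

If $(t_0-\gamma)\kappa\le n<(t_0+\gamma)\kappa$, then $i\le n<pQ$, so
$p\nmid\binom ni$ by Lucas' theorem. Moreover
$\gamma\kappa\le n-i<(t_0-\gamma)\kappa$. Summing Lemma \ref{padic} over
these $n$ gives, for every negligible $\cU$,
$$\phi_\cU(t_0+\gamma)-\phi_\cU(t_0-\gamma)\le
\phi_\cU(t_0-\gamma)-\phi_\cU(\gamma).$$
Thus $\phi(t_0+\gamma)\le2\phi_\cU(t_0-\gamma)-\phi(0^+)$. Taking the
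infimum over $\cU$ gives $\psi(t_0+\gamma)\le2\psi(t_0-\gamma)=0$, again a
contradiction.

Hence $\psi=0$, and so
$\phi(T)=\phi(0^+)\le\lim R(\eta\kappa)/R(T\kappa)$. Any negligible $\cU$
with $\phi_\cU(T)<\phi(T)+\eta$ has the required property. If $\rho=1$,
then $\rk\cU=o(1)$ means that $\cU=0$. $\square$

\section{Picard Bundles}\label{picard}

So far we have used only \eqref{asym}. The inequality in \eqref{hyp} enters
in the next result.

\begin{prop}\label{function}
There is a fixed number $b$ with the following property. For all but
finitely many points $P$ of $C$, there is a function $f\in K$ of degree at
most $b\kappa$ with a pole of order at least $\kappa/2$ at $P$.
\end{prop}
Proof: Denote the first factor of $C\times C$ by $X$. For a divisor $E$ on
$X\times C$, let $\nu(E)$ be its degree on $\{x\}\times C$ and $\xi(E)$ its
degree on $X\times\{y\}$. We write $E_y$ and $E_K$ for its restrictions to
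$X\times\{y\}$ and to the generic fibre $X_K$ of $p_2$. By the Hodge index
theorem, the form
$$\langle E,E'\rangle=\tfrac12\bigl(\nu(E)\xi(E')+\nu(E')\xi(E)
-E\cdot E'\bigr)$$
is positive semi-definite. The fibres of $p_1$ and $p_2$ lie in its kernel.
With $\theta(E)=\langle E,E\rangle$, the Riemann--Roch theorem reads
\begin{equation}\label{rr}
\chi(\cO(E))=(\nu(E)+1-g)(\xi(E)+1-g)-\theta(E).
\end{equation}

Let $\Gamma_1$ and $\Gamma_2$ be the graphs of $F$ and $F^2$. They are the
pullbacks of $\Delta$ and $\Gamma$ under $F\times1$, so
$$\Gamma_1^2=q(2-2g),\qquad\Gamma_2^2=q^2(2-2g),\qquad
\Gamma_1\cdot\Gamma_2=qN,\qquad\theta(\Gamma_1)=qg.$$
Put $l=[\kappa]$ and $D=l\Gamma_1+\Gamma_2$. Write $\nu,\xi,\theta$ for the
invariants of $D$. Then $\nu=l+1$, $\xi=q(q+l)$, and by \eqref{hyp}
$$\theta=q\bigl(g(l^2+q)-l(N-q-1)\bigr)\le qg\bigl(1+(2-\eps)\kappa\bigr).$$

\vspace{6pt}\noindent
{\it Step 1: a system with many sections.}
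Let $\rho=\lceil\eps qg/2\rceil$. By \eqref{asym} we have $\rho\le\xi$,
$g=o(\rho)$ and $q\kappa=o(\rho)$. Choose a line bundle $M$ on $X$ of
degree $\xi+\rho+1-g$, and put
$$V=H^1(X,M^{-1}),\qquad \cE=R^1p_{2*}\bigl(p_1^*M^{-1}(D)\bigr).$$
Up to a twist, $\cE$ is a pullback of a Picard bundle \cite{Sc}. Since
$M^{-1}(D_y)$ has negative degree, $\cE$ is a vector bundle of rank $\rho$
with fibres $H^1(X,M^{-1}(D_y))$. The natural map $V\otimes\cO_C\to\cE$ is
surjective, and $\dim V=\xi+\rho$. By \eqref{rr},
$-\chi(\cE)=-\rho(\nu+1-g)-\theta$, so the degree of $\cE$ is
$$d=\rho\nu+\theta\le\bigl(2-\eps/2+o(1)\bigr)qg\kappa .$$
In particular $d=O(\rho\kappa)=o(\rho g)$.

For fixed $\eta\in(0,1)$, Lemma \ref{sv} gives
$$R(\eta\kappa)\le\rho+\frac{1-\eps/4+o(1)}{1-\eta}\,\xi .$$
We may thus fix $\eta$ so small that
$R(\eta\kappa)+\eta\dim V\le\dim V-\eps\xi/5$. For any fixed $T$,
Proposition \ref{gap} gives a subbundle $\cU$ of rank $o(\rho)$ with
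$R_\cU(T\kappa)\le\dim V-\eps\xi/5$. Choose a point $P$. The elements of
$V$ which vanish at $P$ to order at least $T\kappa$ in $\cE/\cU$ form a
subspace of dimension at least $\eps\xi/5$. Let $s$ be the rank of the
subsheaf of $\cE$ which they generate. A non-zero exterior product of $s$
of them vanishes at $P$ to order at least $(s-\rk\cU)T\kappa$, so
$$s\le\rk\cU+\frac{d}{T\kappa}.$$
Now choose, among all subspaces $S\subset V$ of dimension at least
$\eps\xi/5$, one which generates a subsheaf of least rank, and call this
rank $s$. Since $T$ was arbitrary, $s=o(\rho)$.

\vspace{6pt}\noindent
{\it Step 2: a class which vanishes on the generic fibre.}
Choose distinct points $y_1,y_2,\dots$ of $C$ in succession, as follows.
Let $V^{(J)}\subset V$ consist of the elements which vanish in the fibres
of $\cE$ at $y_1,\dots,y_J$, and let $s_J$ be the rank of the subsheaf that
it generates. Take $y_{J+1}$ general, so that
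$\dim V^{(J+1)}=\dim V^{(J)}-s_J$. We also arrange that $D_{y_1}$ and
$D_{y_2}$ are disjoint. Clearly $\sum_Js_J\le\dim V\le2\xi$.

Let $\Omega\to\infty$ so slowly that $\Omega(s+g)=o(\rho)$. The sum of
$1/J$ over $2\xi/\rho\le J\le\Omega\xi/\rho$ tends to infinity, so some $J$
in this range has $Js_J=o(\xi)$. For this $J$ we have $J\ge2$,
$s_J=o(\rho)$, $J(s+g)=o(\xi)$, and
\begin{equation}\label{room}
\dim V^{(J)}\ge\dim S-Js>J(s_J+g).
\end{equation}

Let $B$ be an effective divisor on $X$ of degree $s_J+g=o(\rho)$, and put
$L=M(B)$. The map $H^1(L^{-1})\to V$ is surjective, and for each $y$ the
kernel of $H^1(L^{-1}(D_y))\to H^1(M^{-1}(D_y))$ has dimension $\deg B$.
By \eqref{room}, the inverse image of $V^{(J)}$ therefore contains a class
$v\ne0$ which vanishes in $H^1(L^{-1}(D_{y_j}))$ for every $j\le J$.

For each $\sigma\in H^0(\cO(B))$ the product $\sigma v$ lies in $V^{(J)}$.
Since $h^0(\cO(B))>s_J$, there is a non-zero
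$\sigma\in H^0(\cO(B))\otimes K$ such that $\sigma v$ vanishes in
$\cE_K=H^1(X_K,M^{-1}(D_K))$. Let $Z$ be the divisor of $\sigma$ on $X_K$.
Then $\deg Z=\deg B$, and $v$ vanishes in $H^1(X_K,L^{-1}(D_K+Z))$.

\vspace{6pt}\noindent
{\it Step 3: a divisor.}
As in Reider's method \cite{Re}, we pass from the class to a bundle of rank
two. Let $0\to\cO_X\to\cA\to L\to0$ be the extension defined by $v$. By
Step 2, the natural inclusions of $\cO$ extend to maps
$$\alpha_j:\cA\to\cO(D_{y_j})\quad(j=1,2),\qquad
\alpha:\cA_K\to\cO(D_K+Z).$$
We regard their values as rational functions on $X\times C$. The sheaf
$\alpha(p_1^*\cA)$ is a fractional ideal containing $\cO$. Outside a finite
set it equals $\cO(E)$ for an effective divisor $E$, and $E_K\le D_K+Z$. On
each component $G$ of $E$ the section $1$ of $\cO(E)$ vanishes, so $\alpha$
induces a non-zero map $p_1^*L|_G\to\cO(E)|_G$. Hence
\begin{equation}\label{nef}
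E\cdot G\ge\nu(G)\deg L\ge0 .
\end{equation}

We have $\alpha_1\ne\alpha_2$, for otherwise these maps would take values
in $\cO_X$ and split the extension. So $\alpha\ne\alpha_j$ for some $j$,
and $\alpha-\alpha_j$ is a non-zero map $L_K\to\cO(E_K+D_{y_j})$.
Consequently
$$\xi(E)\ge\deg L-\xi=\rho+1-g+\deg Z>lq+\deg Z .$$
Thus $\Gamma_2$ is a component of $E$. Its multiplicity is one, because
$\xi(\Gamma_2)=q^2>\deg Z$. We can therefore write $E=D+Y-k\Gamma_1$, where
$Y$ and $k\Gamma_1$ are effective or zero and have no common component.
Then $Y\le E$ and $\xi(Y)\le\deg Z=o(\rho)$. By \eqref{nef},
\begin{align*}
\nu(Y)\deg L&\le E\cdot Y\le(D+Y)\cdot Y\\
&=\xi\,\nu(Y)+\nu\,\xi(Y)+2\nu(Y)\xi(Y)-2\langle D+Y,Y\rangle .
\end{align*}
Here $-2\langle D+Y,Y\rangle\le\theta/2$, since $\theta(D+2Y)\ge0$. As
$\deg L-\xi-2\xi(Y)\sim\rho$ and $\theta=O(\rho\kappa)$, we obtain
$\nu(Y)=O(\kappa)$. So
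$$\nu(E)=O(\kappa),\qquad\xi(E)=O(q^2).$$

\vspace{6pt}\noindent
{\it Step 4: the pole.}
By \eqref{nef} we have $E^2\ge0$, that is,
$\theta(E)\le\nu(E)\xi(E)=O(q^2\kappa)$. Let $\lambda$ be the multiplicity
of $\Gamma_1$ in $E$. Since $E$ contains $\Gamma_2$, the Cauchy--Schwarz
inequality gives
$$qN-2gq\lambda\le E\cdot\Gamma_1
\le q\,\nu(E)+\xi(E)+2\sqrt{qg\,\theta(E)}=o(qg\kappa),$$
where the last step uses $\kappa=o(g)$. Hence $\lambda\ge(1-o(1))\kappa$.

Over a dense open set $X^0\subset X$, complete the section $1$ to a basis
of $\cA$, and let $\tilde f$ be the image of the second basis vector under
$\alpha$. Its polar divisor on $X^0\times C$ is $E$. For all but finitely
many $x$, the function $f=\tilde f(x,\cdot)$ has degree at most $\nu(E)$
and a pole of order $\lambda$ at $P=F(x)$. $\square$

\section{Pencils}\label{pencils}

We now multiply the pencils of Proposition \ref{function}, in the manner of
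Castelnuovo's base-point-free pencil trick. Let $b$ be as in that
proposition.

\begin{lem}\label{growth}
Let $n$ be a positive integer with $n\kappa=o(g)$. Then there is a system
of rank one and degree at most $nb\kappa$ with $R(\kappa/2)\ge(3/2)^n$.
\end{lem}
Proof: We construct effective divisors $E_j$ on $C$ of degree at most
$jb\kappa$, and spaces $S_j\subset H^0(\cO(E_j))$ which generate
$\cO(E_j)$. Let $R_j$ denote the counting function of this system. Start
with $E_0=0$ and the constants.

Given $S_j$, choose a general point $P$. The elements of $S_j$ have
$R_j(\kappa/2)$ different orders of vanishing less than $\kappa/2$ at $P$.
Let $f$ be given by Proposition \ref{function}, with a pole of order
$\lambda\in[\kappa/2,b\kappa]$ at $P$. Put
$$E_{j+1}=E_j+(f)_\infty,\qquad S_{j+1}=S_j+fS_j .$$
If $v\in S_j$ has order $i<\kappa/2$ at $P$, then $fv$ and $v$ have orders
$i$ and $i+\lambda$ as sections of $\cO(E_{j+1})$. As $i$ varies these
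orders are all different, so
$$R_{j+1}\bigl((b+1)\kappa\bigr)\ge2R_j(\kappa/2).$$
On the other hand, Proposition \ref{gap} with $\eta=1/4$ and $T=b+1$ gives
$$R_j(\kappa/2)\ge\tfrac34R_j\bigl((b+1)\kappa\bigr).$$
This holds for all $j\le n$ simultaneously: otherwise we could select on
each curve a value of $j$ for which it fails, and apply the proposition to
the selected systems. The two inequalities prove the lemma. $\square$

\vspace{10pt}\noindent
End of the proof of Theorem \ref{main}: Along the ultrafilter, either
$e\ge3$ or $e=1$.

Suppose that $e\ge3$. Then $\log(2q/p)\ge\frac23\log q$, so by \eqref{hyp}
we may take $n=\lceil2\log q\rceil$ in Lemma \ref{growth}. This gives
$R(\kappa/2)\ge q^{4/5}$. But $R(\kappa/2)\le\lceil\kappa/2\rceil$ for a
system of rank one, a contradiction.

Suppose that $e=1$, and take $n=\lceil\sqrt{g/\kappa}\,\rceil$. Lemma
\ref{growth} gives a line bundle $A$ of degree $o(g)$ such that $h=h^0(A)$
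satisfies $h\kappa/g\to\infty$. With $l=[\kappa]$ as before, we have
$h^0(\omega\otimes A^{-1})\ge g-1-\deg A\ge l+1$. Subtracting general
points from $\omega\otimes A^{-1}$, we obtain a line bundle with $h^0=l+1$
and $h^1=h$, hence of degree $g+l-h$. Its space of global sections
generates a system of rank one and degree $d\le g+l-h$, and $d<p$ by
\eqref{asym}.

For this system, consider the bundle $W$ in the proof of Lemma \ref{sv}.
Each $w_i$ is $0$ or $1$, we have $w_i=0$ for $i>d$, and $\sum w_i=l$. The
space $W_K$ is defined by a linear equation whose coefficients are $p$-th
powers, so it is stable under $\partial^{(1)}$. As in Lemma \ref{padic}, it
follows that $w_i\le w_{i-1}$ for $0<i<p$. Thus $w_i=1$ exactly when $i<l$,
and \eqref{svsum} becomes the St\"ohr--Voloch bound
$$lN\le l(l-1)(g-1)+(q+l)d .$$
Substituting $d\le g+l-h$, and using $l+q/l\le2\kappa+1$, we find
$$N\le q+1+\Bigl(l+\frac ql\Bigr)g-\frac{hq}{l}
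\le q+1+(2\kappa+1)g-h\kappa .$$
Since $h\kappa>3g$, this contradicts \eqref{hyp}, and Theorem \ref{main} is
proved. $\square$

\begin{thebibliography}{99}

\bibitem{DV} V. G. Drinfeld and S. G. Vl\u adu\c t, {\it The number of
points of an algebraic curve}, Funct. Anal. Appl. 17 (1983), 53--54.

\bibitem{HMP} E. Hallouin, P. Moustrou and M. Perret, {\it Refinements on
higher order Weil--Oesterl\'e bounds via a Serre type argument},
arXiv:2506.05212.

\bibitem{HL1} E. W. Howe and K. E. Lauter, {\it Improved upper bounds for
the number of points on curves over finite fields}, Ann. Inst. Fourier 53
(2003), 1677--1737.

\bibitem{HL2} E. W. Howe and K. E. Lauter, {\it New methods for bounding
the number of points on curves over finite fields}, arXiv:1202.6308.

\bibitem{Ih} Y. Ihara, {\it Some remarks on the number of rational points
of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo Sect. IA
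Math. 28 (1981), 721--724.

\bibitem{La} K. Lauter, with an appendix by J-P. Serre, {\it Geometric
methods for improving the upper bounds on the number of rational points on
algebraic curves over finite fields}, J. Algebraic Geom. 10 (2001), 19--36;
arXiv:math/0104247.

\bibitem{Re} I. Reider, {\it Vector bundles of rank $2$ and linear systems
on algebraic surfaces}, Ann. of Math. 127 (1988), 309--316.

\bibitem{Sc} R. L. E. Schwarzenberger, {\it Jacobians and symmetric
products}, Illinois J. Math. 7 (1963), 257--268.

\bibitem{Se} J-P. Serre, {\it Sur le nombre des points rationnels d'une
courbe alg\'ebrique sur un corps fini}, C. R. Acad. Sci. Paris S\'er. I
Math. 296 (1983), 397--402.

\bibitem{St} H. M. Stark, {\it On the Riemann hypothesis in hyperelliptic
function fields}, Proc. Sympos. Pure Math. 24 (1973), 285--302.

\bibitem{SV} K.-O. St\"ohr and J. F. Voloch, {\it Weierstrass points and
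curves over finite fields}, Proc. London Math. Soc. (3) 52 (1986), 1--19.

\bibitem{Za} A. Zaytsev, {\it Optimal curves of low genus over finite
fields}, arXiv:0706.4203.

\end{thebibliography}

\end{document}
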